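# The renormalized mKdV and cubic NLS equations on the circle in negative Sobolev spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the renormalized defocusing mKdV and cubic NLS equations are globally well-posed in $H^s(\mathbb T)$ for all $-\frac12<s<0$, which completes the scaling-subcritical range. The focusing equations have a different threshold: they are globally well-posed for $s\ge-\frac13$ and ill-posed for $s<-\frac13$. Modulo translations (mKdV) or phase rotations (NLS), the flows extend to all $s>-\frac12$ for both signs.

## 1. Introduction

On $\mathbb T=\mathbb R/\mathbb Z$ consider
$$\text{(mKdV)}\quad q_t=-q_{xxx}+6\nu q^2q_x,\qquad\qquad \text{(NLS)}\quad iq_t=-q_{xx}+2\nu|q|^2q,$$
with $q$ real for mKdV. The sign $\nu=1$ is defocusing and $\nu=-1$ is focusing. Let $M=\int|q|^2$ be the conserved mass, and put
$$G_\theta q=q(\cdot+\theta),\ \ \theta_0=-6\nu M\ \ \text{(mKdV)};\qquad G_\theta q=e^{2i\theta}q,\ \ \theta_0=2\nu M\ \ \text{(NLS)}.$$
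Then $u(t)=G_{\theta_0t}q(t)$ solves the *renormalized* equation
$$u_t=-u_{xxx}+6\nu(u^2-M)u_x,\qquad\text{respectively}\qquad iu_t=-u_{xx}+2\nu(|u|^2-2M)u.\tag{1.1}$$
As in [KT, HKV], *global well-posedness in $H^s$* means that the flow on smooth data extends to a continuous map $\mathbb R\times H^s\to H^s$. The extension is then unique and is a one-parameter group.

**Previous results.** Nguyen [N], adapting Christ's method [C], addressed the gap between the well-posedness theory of (1.1) and the scaling exponent $s=-\frac12$. The best results known to us are the following.

- Global well-posedness in $L^2(\mathbb T)$ is due to Bourgain [B] for NLS. For mKdV it is due to Kappeler–Topalov [KT] (defocusing) and Forlano [F] (both signs). Without renormalization both equations are ill-posed for $s<0$ [M].
- Renormalized NLS is well-posed in the Fourier–Lebesgue spaces $\mathcal FL^p$, $p<\infty$, locally [C, GrH] and globally [OW1]. Renormalized mKdV is well-posed there for $2<p<\infty$, locally in the defocusing case and globally for small data [KM]. Each of these spaces lies in some $H^s$ with $s>-\frac12$, and none contains an $H^s$ with $s<0$.
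- Guo–Oh [GO] constructed solutions of renormalized NLS for $s>-\frac18$, without uniqueness or continuous dependence. Killip–Vişan–Zhang [KVZ] proved a priori bounds for $s>-\frac12$.
- There are almost sure results for random data [CO], including a recent preprint on defocusing NLS with white-noise data [D].
- On the line, Harrop-Griffiths–Killip–Vişan [HKV] reached $s>-\frac12$. They use local smoothing, which fails on the circle.

Well-posedness of (1.1) in $H^s(\mathbb T)$ was not known for any $s<0$; see [OS] for a survey of the problem.

**Theorem 1.** For $\nu=1$, both equations (1.1) are globally well-posed in $H^s(\mathbb T)$ for every $-\frac12<s<0$.

**Theorem 2.** Let $\nu=-1$.

(a) Both equations (1.1) are globally well-posed in $H^s(\mathbb T)$ for $-\frac13\le s<0$.

(b) Let $u$ be a smooth solution of (1.1), nonconstant for mKdV and nonzero for NLS. There are smooth solutions $u_N$ with $u_N(0)\to u(0)$ in $H^s$ for every $s<-\frac13$, such that $u_N(t)\not\to u(t)$ in $\mathcal D'$ for every sufficiently small $t\ne0$.

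**Theorem 3.** Let $\nu=\pm1$, $-\frac12<s<0$ and $u_0\in H^s$. There is $w\in C(\mathbb R;H^s)$ with $w(0)=u_0$ and the following property. For any smooth solutions with $u_j(0)\to u_0$ in $H^s$, there are continuous real functions $\theta_j$ such that $G_{\theta_j(t)}u_j(t)\to w(t)$ in $H^s$, locally uniformly in $t$.

For NLS, Theorem 1 is sharp, because norm inflation occurs for $s\le-\frac12$ [OW2]. We make no claim about defocusing mKdV for $s\le-\frac12$, or about unconditional uniqueness.

**Method.** We never estimate the difference of two solutions. Instead we show that the fundamental matrices of the Lax pair form a normal family of entire functions, once one real parameter is removed. A Liouville argument identifies all the limits (§3). It remains to decide when the mass correctly accounts for that parameter. This is done by potential theory for $\nu=1$ (§4), and by dispersive and variational estimates for $\nu=-1$ (§§5–6).

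Uniqueness via Phragmén–Lindelöf and Liouville is classical in inverse spectral theory; see [Z] for a recent use with regular solutions. Analysis on the spectral gaps is used for related purposes in [MO, KM, D].

## 2. The phase function

Fix $\sigma=-s\in(0,\frac12)$ and $R_0,T>0$. A *solution* will be a smooth solution with $\|q(0)\|_{H^{-\sigma}}<R_0$, considered for $|t|\le T$. Implicit constants may depend on $\sigma,R_0,T$, but not on $M$. By [KVZ, Theorem 1.3],
$$\|q(t)\|_{H^{-\sigma}}\lesssim\|q(0)\|_{H^{-\sigma}}\big(1+\|q(0)\|_{H^{-\sigma}}^2\big)^{\sigma/(1-2\sigma)},$$
so all solutions stay in a fixed ball $\mathbb B\subset H^{-\sigma}$.

### The Lax pair

Put $r=\nu\bar q$ and $J=\operatorname{diag}(1,-1)$. The equations are the compatibility conditions for
$$\Psi_x=\begin{pmatrix}\kappa&q\\ r&-\kappa\end{pmatrix}\Psi,\qquad \Psi_t=B\Psi=\begin{pmatrix}B_0&B_+\\B_-&-B_0\end{pmatrix}\Psi,\qquad\Psi(0,0)=I.$$
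For NLS,
$$B_0=i(2\kappa^2-qr),\qquad B_+=i(2\kappa q+q_x),\qquad B_-=i(2\kappa r-r_x).$$
For mKdV, $B_0=-4\kappa^3+2\kappa qr$ and
$$B_+=-4\kappa^2q-2\kappa q_x-q_{xx}+2q^2r,\qquad B_-=-4\kappa^2r+2\kappa r_x-r_{xx}+2qr^2 .$$
The matrix $\Psi$ is entire in $\kappa$ of order at most $3$, has determinant $1$, and satisfies
$$\Psi(-\bar\kappa)=Q\overline{\Psi(\kappa)}Q^{-1},\qquad Q=\begin{pmatrix}0&1\\ \nu&0\end{pmatrix}.\tag{2.1}$$
For $\kappa\in i\mathbb R$ it therefore lies in $SU(1,1)$ if $\nu=1$, and in $SU(2)$ if $\nu=-1$.

### Floquet solutions

Let $\eta=(1-2\sigma)/10$ and $\beta=1-\sigma-2\eta>\frac12$. For large $K_0$ put
$$\Omega=\{\kappa:\operatorname{Re}\kappa>\max(K_0,|\kappa|^{1-\eta})\}.$$
The space $H^\beta$ is an algebra, and its elements are multipliers of $H^{-\sigma}$. For $0\le\gamma\le\beta$, the operators $(2\kappa\pm\partial)^{-1}:H^{-\sigma}\to H^\gamma$ have norm $\lesssim|\kappa|^{\gamma+\sigma}/\operatorname{Re}\kappa$. For $\gamma=\beta$ this is at most $|\kappa|^{-\eta}$.

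Hence, for $q\in\mathbb B$ and $\kappa\in\Omega$, contraction in $H^\beta$ gives unique small solutions of
$$(2\kappa+\partial)m=r-qm^2,\qquad(2\kappa-\partial)n=-q+rn^2.\tag{2.2}$$
They are holomorphic in $\kappa$ and continuous in $q$, and
$$\|m\|_{H^\gamma}+\|n\|_{H^\gamma}\lesssim|\kappa|^{\gamma+\sigma}/\operatorname{Re}\kappa\qquad(0\le\gamma\le\beta).\tag{2.3}$$
Let $m_1=(2\kappa+\partial)^{-1}r$ and $n_1=-(2\kappa-\partial)^{-1}q$. Then $m-m_1$ and $n-n_1$ obey (2.3) with an extra factor $|\kappa|^{-2\eta}$. The construction also works on the disc of radius $\frac12\operatorname{Re}\kappa$ about $\kappa$, so a $\kappa$-derivative gains a factor $1/\operatorname{Re}\kappa$ in (2.3). The pair $(m,n)$ determines $q$, since
$$(1-m^2n^2)q=n^2(2\kappa+\partial)m-(2\kappa-\partial)n.\tag{2.4}$$

We use the notation
$$a=\int qm,\qquad p=\kappa+a,\qquad b=\|m\|_\infty+\|n\|_\infty,\qquad d=\|m\|_2+\|n\|_2 .$$
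Thus $|a|+b\lesssim|\kappa|^{-\eta}$ on $\Omega$, and $|a|\lesssim\kappa^{2\sigma-1}$ for real $\kappa$.

For smooth $q$, the vectors $e^{\int_0^x(\kappa+qm)}(1,m)^T$ and $e^{\int_0^x(rn-\kappa)}(n,1)^T$ solve the $x$-equation. Their Wronskian is constant, so $\int rn=-a$, and their Floquet multipliers are $e^{\pm p}$. The matrix $\Psi$ conjugates the monodromy matrices at different $(t,x)$. Consequently $p$ is conserved, and
$$\Psi(t,x)F^0(0,0)=F^0(t,x)e^{\Phi(t,x)J},\qquad F^0=\frac1{\sqrt{1-mn}}\begin{pmatrix}1&n\\m&1\end{pmatrix},\tag{2.5}$$
where $\Phi(0,0)=0$ and
$$\Phi_x=\kappa+\tfrac12(qm-rn),\qquad\Phi_t=B_0+\tfrac12(B_+m-B_-n).\tag{2.6}$$
We write $\psi^+,\psi^-$ for the columns of (2.5).

Let $\Pi$ be the mean-zero primitive of $\frac12(qm-rn)-a$, and put $F_q=F^0e^{\Pi J}$. Then $F_q(x)$ is defined and continuous for $q\in\mathbb B$, and $F_q=I+O(|\kappa|^{-\eta})$ uniformly in $x$. With $\Theta=\int_0^1[\Phi(t,x)-\Phi(0,x)]\,dx$, we have
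$$\Psi(t,x)=F_{q(t)}(x)\,e^{(\Theta+px)J}\,F_{q(0)}(0)^{-1}.\tag{2.7}$$

**Lemma 4.** If a set of initial data is precompact in $H^{-\sigma}$, so is the set of all the corresponding $G_\theta q(t)$.

*Proof.* We argue as in [KVZ]. For real $\kappa$,
$$\nu\operatorname{Re}a=\sum_{\xi\in2\pi\mathbb Z}\frac{2\kappa|\hat q(\xi)|^2}{4\kappa^2+\xi^2}+O(\kappa^{2\sigma-1-2\eta}).$$
Integrate against $\kappa^{-2\sigma}d\kappa$ over $(K,\infty)$ and use conservation of $a$:
$$\sum\frac{|\hat q(t,\xi)|^2}{(K+|\xi|)^{2\sigma}}\lesssim\sum\frac{|\hat q(0,\xi)|^2}{(K+|\xi|)^{2\sigma}}+K^{-2\eta}.\tag{2.8}$$
The right side tends to $0$ uniformly as $K\to\infty$. ∎

### The function $D$

Define the holomorphic function $D(t,\cdot)$ on $\Omega$ by
$$\Theta=\ell\cdot\big(t(\omega-\theta_0)+D\big),\qquad(\ell,\omega)=\begin{cases}(i,\ 2\kappa^2+4\kappa a)&\text{NLS},\\(p,\ -4\kappa^2-8\kappa a)&\text{mKdV}.\end{cases}$$
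For large real $\kappa$ it does not depend on the choice of $\sigma$. Fix a real $\kappa_0\in\Omega$.

**Proposition 5.** (a) For each fixed solution, $D(t,\kappa)\to0$ as $\kappa\to+\infty$.

(b) On $\Omega$ we have $\partial_\kappa D=\int_0^t\mathcal E\,dt'+O(|\kappa|^{-2})$, where
$$\mathcal E=\begin{cases}\displaystyle2\int\frac{(qm-rn)mn}{1-mn}\,dx&\text{NLS},\\[2mm] \displaystyle-16\kappa\int(m+\nu n)(m^3+\nu n^3)\,dx+O\big(|\kappa|(d^4+b^4d^2)\big)&\text{mKdV}.\end{cases}$$
In both cases $|\mathcal E|\lesssim b^2|\kappa|^{2\sigma+1}/(\operatorname{Re}\kappa)^2$.

(c) On $\Omega$ we have $|D(t,\kappa)-\operatorname{Re}D(t,\kappa_0)|\lesssim|\kappa|^{1-\eta}$.

*Proof.* (a) For smooth $q$, $m=r/2\kappa+O(\kappa^{-2})$ and $n=-q/2\kappa+O(\kappa^{-2})$. Hence $2\kappa a\to\nu M$, and (2.6) gives
$$\Phi_t=2i\kappa^2+O(\kappa^{-1})\quad\text{(NLS)},\qquad\Phi_t=-4\kappa^3+O(1)\quad\text{(mKdV)}.\tag{2.9}$$
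Substituting in the definition of $D$ proves (a).

(b) The matrix $Y=F^0e^{\Phi J}$ satisfies $(Y^{-1}Y_\kappa)_x=Y^{-1}JY$ and $(Y^{-1}Y_\kappa)_t=Y^{-1}B_\kappa Y$. Moreover
$$(Y^{-1}Y_\kappa)_{11}=\Phi_\kappa+\Gamma,\qquad \Gamma=\frac{mn_\kappa-nm_\kappa}{2(1-mn)},\qquad\int|\Gamma|\,dx\lesssim|\kappa|^{-2}.$$
The first identity gives $p'=\int\frac{1+mn}{1-mn}\,dx$.

*NLS.* The second identity reads
$$(\Phi_\kappa+\Gamma)_t=\frac{4i\kappa(1+mn)+2i(qm-rn)}{1-mn}.$$
The integral of the right side is $i(4\kappa p'+4a+\mathcal E)=i(\omega'+\mathcal E)$, which gives the formula. By duality and the description of $H^\sigma$ by differences, $|\mathcal E|\lesssim b^2(\|m\|_{H^\sigma}+\|n\|_{H^\sigma})$.

*mKdV.* Choose $\iota$ with $\iota^2=\nu$, and put $\tilde m=m/\iota$, $\tilde n=\iota n$. If $\psi$ solves the Lax pair, then $y=\psi_1+\psi_2/\iota$ and $z=\psi_1-\psi_2/\iota$ satisfy
$$y_x=\kappa z+\iota qy,\qquad y_t=\kappa(2V-4\kappa^2)z+\tfrac12(\iota B_++B_-/\iota)y,\qquad V=\nu q^2+\iota q_x .$$
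Up to a constant, $\Xi=\Phi+\frac12\log\frac{1+\tilde m}{1+\tilde n}$ equals $\frac12\log(y^+/y^-)$. Therefore
$$\Xi_t=(2V-4\kappa^2)\,\Xi_x,\qquad\Xi_x=\frac{\kappa(1-mn)}{(1+\tilde m)(1+\tilde n)}=\kappa(e-o),\tag{2.10}$$
where
$$e=1+\frac{\tilde m^2}{1-\tilde m^2}+\frac{\tilde n^2}{1-\tilde n^2},\qquad o=\frac{\tilde m}{1-\tilde m^2}+\frac{\tilde n}{1-\tilde n^2}.$$
Since $\int\Xi_x=p$ for both choices of $\iota$, we have $\int e=p/\kappa$.

Let $X=\Xi/p$. Then $X_\kappa$ is periodic, and (2.10) gives
$$(X_\kappa X_x)_t=\big((2V-4\kappa^2)X_\kappa X_x\big)_x-8\kappa X_x^2.$$
Integration in $x$ thus eliminates the singular coefficient $V$. By (2.3),
$$\Big|\int X_\kappa(X_x-1)\Big|\le\|X_{x\kappa}\|_1\|X_x-1\|_1\lesssim|\kappa|^{-2},\qquad \partial_\kappa\Big[\frac1p\int\log\frac{1+\tilde m}{1+\tilde n}\Big]=O(|\kappa|^{-2}).$$
Averaging over $\pm\iota$, we obtain
$$\partial_\kappa(\Theta/p)=-\frac{8\kappa^3}{p^2}\int_0^t\!\!\int(e^2+o^2)+O(|\kappa|^{-2}).$$
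Taylor expansion gives
$$e^2+o^2=3e-3+\frac{1+mn}{1-mn}+2(m+\nu n)(m^3+\nu n^3)+O\big((|m|+|n|)^6\big).$$
Both $p/\kappa-1$ and $p'-1$ are $O(d^2)$. Hence
$$\frac{\kappa^2}{p^2}\Big(\frac{3p}\kappa-3+p'\Big)=\frac p\kappa+p'-1+O(d^4)=-\frac{\omega'}{8\kappa}+O(d^4).$$
This gives the formula for $\mathcal E$ and the bound $|\mathcal E|\lesssim|\kappa|b^2d^2$.

(c) By (b), $|\partial_\kappa D|\lesssim|\kappa|^{-\eta}$. Integrate along the real axis and then along a circular arc. It remains to bound $\operatorname{Im}D(t,\kappa_0)$, which vanishes for mKdV. For NLS, real $\kappa$ and $\psi=\psi^+$, the $t$-equation gives
$$\frac d{dt}\int_0^1\log(|\psi_1|^2-\nu|\psi_2|^2)\,dx=8\kappa\int\frac{\operatorname{Re}(iqm)}{1-\nu|m|^2}\,dx=O(\kappa^{2\sigma}).\tag{2.11}$$
So $\operatorname{Re}\Theta(t,\kappa_0)$ is bounded, and hence so is $\operatorname{Im}D(t,\kappa_0)$. ∎

## 3. Rigidity of limits

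Fix $t$ and $u_0$ with $\|u_0\|_{H^{-\sigma}}<R_0$. Call $(w,D)$ a *limit pair* if there are renormalized solutions $u_j$ with $u_j(0)\to u_0$, times $t_j\to t$, and real numbers $\theta_j$ such that
$$G_{\theta_j}u_j(t_j)\to w\ \text{ in }H^{-\sigma},\qquad D_j(t_j,\cdot)+\theta_j\to D\ \text{ locally uniformly in }\Omega .$$
Then $|D|\lesssim|\kappa|^{1-\eta}$, and $(G_\theta w,D+\theta)$ is also a limit pair for every real $\theta$.

**Proposition 6.** Any two limit pairs are related by $(\tilde w,\tilde D)=(G_\theta w,D+\theta)$ for some $\theta\in\mathbb R$.

*Proof.* Constants in this proof may depend on the pairs.

*Step 1: entire limits.* Let $\vartheta=\theta_j+\theta_0t_j$, with $\theta_0$ computed from $u_j$. Put $\Psi_j(x)=e^{i\vartheta J}\Psi(t_j,x)$ for NLS and $\Psi_j(x)=\Psi(t_j,x+\vartheta)$ for mKdV, where $0\le x\le1$. This matrix satisfies (2.1) and solves the $x$-equation with potential $w_j=G_{\theta_j}u_j(t_j)$. By (2.7),
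$$\Psi_j(x)=F_{w_j}(x)\exp\big\{\big(\ell_j(t_j\omega_j+D_j+\theta_j)+p_jx\big)J\big\}F_{u_j(0)}(0)^{-1}\quad\text{on }\Omega.\tag{3.1}$$
So $\Psi_j$ converges on $\Omega$, and $\log\|\Psi_j\|\lesssim|\kappa|^3$ there uniformly in $j$.

Choose $K_1$ so that $\Sigma=\{|\kappa|\ge K_1,\ |\arg\kappa|\le5\pi/12\}\subset\Omega$. By (2.1) the same bound holds on $-\Sigma$. The complement of $\Sigma\cup-\Sigma$ consists of a disc and two sectors of opening $\pi/6$, and $\operatorname{Re}\kappa^4\ge|\kappa|^4/2$ in these sectors. Each $\Psi_j$ has order at most $3$, so the maximum principle applies to $e^{-\kappa^4}\Psi_j$ on this complement. It gives $\log\|\Psi_j\|\lesssim\langle\kappa\rangle^4$ on $\mathbb C$, uniformly in $j$. By Vitali's theorem, $\Psi_j(x)$ converges to an entire function $\Psi_\infty(x)$.

Do the same for the second pair, and set $R(x,\kappa)=\tilde\Psi_\infty(x)\Psi_\infty(x)^{-1}$. This is entire of order at most $4$ and satisfies (2.1). The limits of $p_j,\ell_j,\omega_j$ depend only on $u_0$, so
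$$R(x,\kappa)=F_{\tilde w}(x)e^{\delta J}F_w(x)^{-1},\qquad\delta=\ell\,(\tilde D-D),\qquad\kappa\in\Omega.\tag{3.2}$$
Write $R=R(0,\cdot)$ and $h=\log^+(\|R\|/2)$. Then $h$ is subharmonic, and $h=|\operatorname{Re}\delta|+O(1)$ on $\Omega$. The Phragmén–Lindelöf principle in the two narrow sectors shows that, for $0\le\gamma\le2$,
$$h\lesssim|\kappa|^\gamma\text{ on }\Sigma\quad\Longrightarrow\quad h\lesssim\langle\kappa\rangle^\gamma\text{ on }\mathbb C.\tag{3.3}$$

*Step 2: the imaginary axis.* With $\eta_1=\eta/32$, we claim that for large $N$
$$|\{\xi\in[-N,N]:h(i\xi)>0\}|\lesssim N^{1-2\eta_1}.\tag{3.4}$$
For $\nu=-1$ this set is empty, since $R(i\xi)$ is unitary.

Let $\nu=1$, and let $\mathcal M=\Psi_\infty(1)\Psi_\infty(0)^{-1}$ be the limiting monodromy matrix. On $\Omega$ it equals $F_w(0)e^{pJ}F_w(0)^{-1}$. Hence $R\mathcal M=\tilde{\mathcal M}R$ everywhere. Solutions of the $x$-equation satisfy
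$$(|\psi_1|^2-|\psi_2|^2)_x=2\operatorname{Re}\kappa\,(|\psi_1|^2+|\psi_2|^2).$$
By Gronwall's inequality and passage to the limit, $f=e^\kappa/\mathcal M_{11}$ satisfies $|f|\le1$ for $\operatorname{Re}\kappa\ge0$. Also $f(N)=1+O(N^{-\eta})$. Since $|1-f|^2\le2\operatorname{Re}(1-f)$, Poisson's formula at $N$ gives
$$\int_{-N}^N|1-f(i\xi)|^2d\xi\lesssim N^{1-\eta}.$$
Thus $|1-f|\le N^{-\eta/4}$ outside a set of measure $O(N^{1-\eta/2})$. At such points, membership in $SU(1,1)$ forces $\mathcal M(i\xi)=e^{i\xi J}+O(N^{-\eta/8})$. The same holds for $\tilde{\mathcal M}$.

Discard also those $\xi$ with $|\sin\xi|<N^{-\eta/16}$. At the remaining points, $R\mathcal M=\tilde{\mathcal M}R$ gives $|R_{12}|\lesssim N^{-\eta/16}\|R\|$. In $SU(1,1)$ we have $\|R\|\le1+2|R_{12}|$, so $\|R\|\le2$ there. This proves (3.4).

Let $h^*(\varrho)=\max_{|\kappa|\le\varrho}h$. Estimating harmonic measure in a half-disc, we deduce that for large $\varrho$
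$$h(\kappa)\lesssim h^*(\varrho)\Big(\frac{|\operatorname{Re}\kappa|}\varrho+\min\Big\{1,\frac{\varrho^{1-2\eta_1}}{|\operatorname{Re}\kappa|}\Big\}\Big),\qquad|\kappa|\le\varrho/2.\tag{3.5}$$

*Step 3: reduction to sublinear growth.* For NLS, (3.3) already gives $h\lesssim\langle\kappa\rangle^{1-\eta}$. For mKdV it gives $h\lesssim\langle\kappa\rangle^\gamma$ for some $\gamma\in(1,2)$, and we may assume $\gamma-1\notin\eta_1\mathbb Z$.

For large $L$, the map $\varphi(z)=z+L(1+z)^{1-\eta_1}$ sends $\{\operatorname{Re}z\ge0\}$ into $\Omega$. By Rouché's theorem, every sufficiently large $\kappa\in\Sigma$ equals $\varphi(z)$ for some $z=\kappa+O(|\kappa|^{1-\eta_1})$.

The harmonic function $U=\operatorname{Re}\delta\circ\varphi$ is $O(\langle z\rangle^\gamma)$. Since $\operatorname{Re}\varphi(iy)\approx\langle y\rangle^{1-\eta_1}$, (3.5) gives $U(iy)=O(\langle y\rangle^{\gamma-\eta_1})$. These boundary values have a harmonic extension that is $O(\langle z\rangle^{\gamma-\eta_1})$: use the Poisson kernel, subtracting $\operatorname{Re}z/(\pi(1+y^2))$ from it if $\gamma-\eta_1>1$. The difference between $U$ and this extension vanishes on the boundary and grows subquadratically. By reflection it is a multiple of $\operatorname{Re}z$. Thus, for some real $\theta$,
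$$U(z)=\theta\operatorname{Re}z+O(\langle z\rangle^{\gamma-\eta_1}).$$
If $\gamma-\eta_1>1$, then (3.3) lets us replace $\gamma$ by $\gamma-\eta_1$ and repeat. After finitely many steps we get $\operatorname{Re}\delta=\theta\operatorname{Re}\kappa+O(|\kappa|^{\gamma'})$ on $\Sigma$, with $\gamma'<1$.

Replace $(w,D)$ by $(G_\theta w,D+\theta)$. This replaces $\delta$ by $\delta-\theta p$. So for both equations we may assume $h\lesssim\langle\kappa\rangle^{\gamma'}$ with $\gamma'<1$.

*Step 4: Liouville's theorem.* Take $\varrho=LN$ in (3.5), with $L\ge4$, and use the sub-mean value inequality on discs of radius $N$. This gives $h^*(N)\le(C/L)h^*(LN)$ for all $N\ge N(L)$, with $C$ independent of $L$. Choose $L$ with $CL^{\gamma'-1}<1$ and iterate. We get $h\equiv0$, so $R$ is constant.

Let $\kappa\to+\infty$ in (3.2) and use (2.1). This shows that $R=e^{i\theta'J}$ and $\delta\to i\theta'$ for some real $\theta'$. For mKdV, $\delta$ is real on the real axis, so $\theta'=0$. For NLS we arrange $\theta'=0$ by passing to $(G_{\theta'}w,D+\theta')$.

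Now $\operatorname{Re}\delta$ is bounded on $\Omega$. For each $x$, the function $R(x,\cdot)$ is therefore bounded on $\Sigma$, hence on $\mathbb C$, and so equals its limit $I$. Thus $F_{\tilde w}e^{\delta J}=F_w$, and $w,\tilde w$ have the same $m$ and $n$. By (2.4), $\tilde w=w$. Then $e^\delta\equiv1$, so $\delta\equiv0$. ∎

**Proof of Theorem 3.** Put $\theta_j(t)=-\operatorname{Re}D_j(t,\kappa_0)$, and let $t_j\to t$. By Lemma 4, Proposition 5(c) and Montel's theorem, every subsequence of
$$\big(G_{\theta_j(t_j)}u_j(t_j),\ D_j(t_j,\cdot)+\theta_j(t_j)\big)$$
has a further subsequence converging to a limit pair with $\operatorname{Re}D(\kappa_0)=0$. By Proposition 6 there is only one such pair. Call its first component $w(t)$. Convergence along all sequences $t_j\to t$ implies that $w$ is continuous and that the convergence is locally uniform. ∎

**Corollary 7.** Equation (1.1) is globally well-posed in $H^{-\sigma}$ provided that, for every $T$ and every $H^{-\sigma}$-convergent sequence of smooth data,
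$$\lim_{\kappa\to+\infty}\ \sup_j\sup_{|t|\le T}|D_j(t,\kappa)|=0.\tag{3.6}$$

*Proof.* Let $t_j\to t$. We have just seen that $\operatorname{Re}D_j(t_j,\kappa)+\theta_j(t_j)$ converges for each $\kappa$. By (3.6), $\theta_j(t_j)$ is a Cauchy sequence, so $u_j(t_j)$ converges. The smooth flow therefore maps Cauchy sequences in $\mathbb R\times H^{-\sigma}$ to Cauchy sequences, and so it extends continuously. ∎

## 4. The defocusing case

Let $\nu=1$. Theorem 1 follows from Corollary 7 and the estimate
$$|D(t,\kappa)|\lesssim\kappa^{-\eta}\qquad\text{for large real }\kappa,\tag{4.1}$$
which we now prove.

### Reduction to finite-gap solutions

By classical well-posedness, $D(t,\kappa)$ is continuous in $q(0)\in H^3$. Finite-gap potentials are dense in $H^3(\mathbb T;\mathbb C)$ [GK], so for NLS it suffices to consider them.

Real finite-gap potentials are also dense among real potentials. Indeed, for real $q$, the function $y=\psi_1+\psi_2$ solves $y''=(\kappa^2+V)y$ with $V=q'+q^2$. Approximate $V$ by finite-gap Hill potentials $V_j$ [MO]. Let $c=\int q$, and let $y_j>0$ be the principal periodic eigenfunction of $-(\partial+c)^2+V_j$. Then $q_j=c+y_j'/y_j\to q$, and $q_j'+q_j^2-V_j$ is constant, so $q_j$ is finite-gap.

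We use the following standard facts about finite-gap potentials [GK; GH, Chapter 3]. Write $\kappa=i\xi$ on the imaginary axis, and let $O\subset\mathbb R$ be the union of the finitely many open gaps.

- The functions $p,m,n$ extend holomorphically to $\operatorname{Re}\kappa>0$, where $|m|,|n|<1$. The function $a$ is continuous up to the boundary and vanishes at infinity.
- The function $v(\xi)=\operatorname{Re}p(i\xi)$ is positive on $O$ and zero elsewhere. The function $\operatorname{Im}p(i\xi)$ is nondecreasing. It is constant on each gap, with distinct values in $\pi\mathbb Z$ on distinct gaps.
- The functions $m$ and $1/n$ are the two branches of a meromorphic function on the compact hyperelliptic curve branched over $\partial O$. In particular $m,n$ are holomorphic at $\infty$.
- The closure of each gap contains exactly one eigenvalue for the boundary condition $\psi_1+\psi_2=0$ at $x=0,1$. If this eigenvalue is interior, exactly one of $1+m$, $1+n$ (at $x=0$) vanishes there, and the zero is simple. These functions have no other zeros in the gap.

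### The Green operator

Let
$$\mathsf Hf(\xi)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{f(\mu)}{\xi-\mu}d\mu,\qquad\Lambda=\partial_\xi\mathsf H=|\partial_\xi|,\qquad\mathcal Cf(\kappa)=\frac1\pi\int\frac{f(\xi)}{\kappa-i\xi}d\xi,$$
and write $\langle f_1,f_2\rangle=\int f_1f_2$. The boundary value of $\mathcal Cf$ is $f-i\mathsf Hf$. Comparing real parts on the boundary gives
$$a=\mathcal Cv,\qquad\tfrac i2a^2=\mathcal C(v\,\mathsf Hv),\qquad\frac1\pi\int v=\frac M2 .\tag{4.2}$$
Since $\operatorname{Re}a(N)\lesssim N^{2\sigma-1}$ for large $N$,
$$\int_{-N}^Nv\lesssim N^{2\sigma}\qquad(N\ge1).\tag{4.3}$$

Let $\mathsf g$ be the Green function of $\mathbb C\setminus(\mathbb R\setminus O)$, with singularity $-\log|\xi-\mu|$. Put $\mathcal Gf(\xi)=\frac1\pi\int_O\mathsf g(\xi,\mu)f(\mu)\,d\mu$. For continuous $f$, this is the unique continuous function that vanishes off $O$ and satisfies $\Lambda\mathcal Gf=f$ in $O$. The operator $\mathcal G$ is symmetric and preserves positivity. If $f\ge0$, then $f1_O-\Lambda\mathcal Gf$ is a positive measure without atoms (the balayage of $f1_O$). Hence $\mathsf H\mathcal Gf$ is continuous and $(\mathsf H\mathcal Gf)'\le f$ on $\mathbb R$.

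Since $\operatorname{Im}p=\xi-\mathsf Hv$ is constant on gaps, $v=\mathcal G1$. The Cauchy–Schwarz inequality then gives
$$|\langle\mathcal Gf_1,f_2\rangle|^2\le\int|f_1|^2v\int|f_2|^2v.\tag{4.4}$$

For large real $\kappa$ set
$$g=(\kappa-i\xi)^{-1},\qquad W=|g|^{-1},\qquad w_1=\mathcal Gg,\qquad w_2=\mathcal G(W^{-2}).$$
We have $\mathsf H(\xi f)=\xi\mathsf Hf-\frac1\pi\int f$, and so $\Lambda(\xi f)=\xi\Lambda f+\mathsf Hf$. Applying $\Lambda$ on $O$ therefore verifies the identities
$$\mathcal G\xi=\xi v-\mathcal G(\mathsf Hv),\qquad\mathcal G\xi^2=\xi^2v+\tfrac M2v-2\mathcal G(\xi\mathsf Hv),\tag{4.5}$$
$$w_1=g\,\big(v-i\mathcal G(\mathsf Hw_1)\big),\qquad w_2=W^{-2}\big(cv+2\mathcal G\mathsf H(\xi w_2)\big).\tag{4.6}$$
Here $c=1+\frac1\pi\int w_2=1+\frac1\pi\int vW^{-2}=O(1)$.

**Lemma 8.** We have $|\mathsf Hv|\lesssim\langle\xi\rangle^\sigma$, $\ |w_1|\lesssim v/W$, and $|\mathsf Hw_1|+|\mathsf H(\xi w_2)|\lesssim W^{\sigma-1}$.

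*Proof.* Let $f\ge0$, $\xi\in\mathbb R$ and $\epsilon>0$. We use the one-sided bound $(\mathsf H\mathcal Gf)'\le f$. Up to an error $\epsilon\sup_{|\mu-\xi|\le\epsilon}f(\mu)$, the value $\mathsf H\mathcal Gf(\xi)$ is at most a smooth average of $\mathsf H\mathcal Gf$ over $[\xi-\epsilon,\xi]$, and at least such an average over $[\xi,\xi+\epsilon]$. So there is a convex combination $\phi$ of the two averaging kernels such that, with $k=-\mathsf H\phi$,
$$\mathsf H\mathcal Gf(\xi)=\int k\,\mathcal Gf+O\Big(\epsilon\sup_{|\mu-\xi|\le\epsilon}f\Big).\tag{4.7}$$
Since $\phi$ is a bump of width $\epsilon$ and integral one,
$$|k(\mu)|\lesssim\frac1{\epsilon+|\xi-\mu|},\qquad\Big|\xi k(\mu)-\frac1\pi\Big|\lesssim\frac{\epsilon+|\mu|}{\epsilon+|\xi-\mu|}.$$
Taking $f=1$ and $\epsilon=\langle\xi\rangle^\sigma$, and using (4.3), proves the bound on $\mathsf Hv$.

From now on let $\epsilon=W(\xi)^\sigma$. Split the next integral at $|\mu-\xi|=W(\xi)/2$. By (4.3),
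$$\int\Big(\frac1{W(\mu)}+\frac\epsilon{W(\mu)^2}\Big)\frac{v(\mu)\,d\mu}{\epsilon+|\xi-\mu|}\lesssim W(\xi)^{\sigma-1}.\tag{4.8}$$
Let $A=\sup_OW^2w_2/v$. It is finite because $w_2\le\kappa^{-2}v$ and $O$ is bounded. By (4.7) and (4.8),
$$|\mathsf H(\xi w_2)|=\Big|\xi\mathsf Hw_2-\frac1\pi\int w_2\Big|\lesssim(1+A)W^{\sigma-1}.$$
Then (4.6) gives $A\le c+C(1+A)\kappa^{\sigma-1}$. Hence $A\lesssim1$ for large $\kappa$, which bounds $\mathsf H(\xi w_2)$.

By Cauchy–Schwarz, $\mathcal G(W^{-1})\le(vw_2)^{1/2}\lesssim v/W$, which bounds $w_1$. Finally, apply (4.7) and (4.8) to the positive and negative parts of $\operatorname{Re}g$ and $\operatorname{Im}g$ to bound $\mathsf Hw_1$. ∎

**Lemma 9.** If the points $\mu_j$ lie in distinct gaps, then $\sum_{|\mu_j|\le N}v(\mu_j)\lesssim N^{1/2+\sigma}$ for $N\ge1$.

*Proof.* The positive measure $\rho=d\operatorname{Im}p=1-\Lambda v$ has mass at least $\pi$ between any two gaps. By the bound on $\mathsf Hv$, the sum has $O(N)$ terms.

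Let $\tau=N^{\sigma-1/2}$, and let $f=\operatorname{Re}a(\tau+i\,\cdot)$ be the Poisson integral of $v$. The function $\operatorname{Re}p'$ is the Poisson integral of $\rho$, so it is nonnegative. Hence $v\le\tau+f$ and $1-\Lambda f\ge0$.

An interval $I$ of length $\tau$ contains at most $1+\rho(I)/\pi\lesssim1+\int_I(1-\Lambda f)$ of the points. By Harnack's inequality, the values of $f$ on $I$ are comparable. With $\chi=N^2/(N^2+\xi^2)$, we get
$$\sum_{|\mu_j|\le N}v(\mu_j)\lesssim N\tau+\int\chi f\,(\tau^{-1}+1-\Lambda f).$$
By (4.3), $\int_{-L}^Lf\lesssim L^{2\sigma}$ for $L\ge1$, and $f\lesssim\langle\xi\rangle^{2\sigma}/\tau$. In particular $\int\chi f\lesssim N^{2\sigma}$. The singular integral formula for $\Lambda$ gives $2f\Lambda f\ge\Lambda(f^2)$, and direct computation gives $|\Lambda\chi|\le\chi/N$. So
$$-\int\chi f\Lambda f\le\frac1{2N}\int\chi f^2\lesssim N^{4\sigma-1}/\tau\le N^{2\sigma}/\tau .$$
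The total is $O(N\tau+N^{2\sigma}/\tau)=O(N^{1/2+\sigma})$. ∎

### Proof of (4.1)

Let $y^\pm=\psi_1^\pm+\psi_2^\pm$ and
$$S(\kappa)=\frac12\log\frac{y^+(t,0)\,y^-(0,0)}{y^-(t,0)\,y^+(0,0)},$$
with the branch for which $S=\Theta+O(|\kappa|^{-\eta})$ on $\Omega$. The function $S$ is holomorphic in the right half-plane, and $e^{2S}$ is meromorphic on the finite part of the spectral curve.

For imaginary $\kappa$, the symmetry $\psi\mapsto Q\bar\psi$ conjugates $\psi_1+\psi_2$. It exchanges the two Floquet directions off $O$ and fixes each of them on $O$. Hence $|e^{2S}|=1$ off $O$, including the endpoints of the gaps, and $e^{2S}$ is real on $O$.

It follows that $\operatorname{Re}S$ vanishes off $O$ and extends evenly and harmonically across the gaps, apart from singularities $\pm\frac12\log|\kappa-i\mu|$. Here $\mu$ runs over the interior eigenvalues at times $0$ and $t$, so there are at most two per gap.

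Let $P=2i\kappa^2$ for NLS and $P=-4\kappa^3$ for mKdV. On the imaginary axis $\operatorname{Re}P=0$, and the normal derivative of $\operatorname{Re}P$ is $f_P=-4\xi$, respectively $f_P=12\xi^2$. By (2.6) and (2.9), $S-tP$ is holomorphic at infinity. It vanishes there: for NLS by (2.9), and for mKdV because its value is both real and purely imaginary. Therefore
$$S=tP+t\,\mathcal C\mathcal Gf_P+\frac12\sum_\mu\pm\,\mathcal C[\mathsf g(\cdot,\mu)].\tag{4.9}$$
Indeed, with the appropriate signs, the real part of the difference vanishes off $O$ and at infinity, and extends evenly and harmonically across $O$. So it is zero by the maximum principle.

For real $\kappa$ we have $\mathcal C[\mathsf g(\cdot,\mu)](\kappa)=w_1(\mu)$. By Lemmas 8 and 9, the sum in (4.9) is $O(\kappa^{\sigma-1/2})$.

*NLS.* By (4.2) and (4.5),
$$\mathcal C\mathcal Gf_P=4i\kappa a-2iM+\tfrac4\pi\langle w_1,\mathsf Hv\rangle .$$
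By (4.6), (4.2), (4.4) and Lemma 8,
$$\langle w_1,\mathsf Hv\rangle=\tfrac{i\pi}2a^2-i\langle\mathcal G\mathsf Hw_1,g\,\mathsf Hv\rangle=O\Big(|a|^2+\int vW^{2\sigma-2}\Big)=O(\kappa^{4\sigma-2}).$$
Thus $\Theta=it(\omega-\theta_0)+O(\kappa^{-\eta})$.

*mKdV.* Here $v$ is even, and (4.5) gives
$$\mathcal C\mathcal Gf_P=6Mp-12\kappa^2a-\tfrac{24\kappa}\pi\langle w_2,\xi\mathsf Hv\rangle .$$
In the same way as before,
$$\langle w_2,\xi\mathsf Hv\rangle=c\pi\operatorname{Im}\big(\tfrac i2a^2\big)+2\langle\mathcal G\mathsf H(\xi w_2),\xi W^{-2}\mathsf Hv\rangle=O(\kappa^{4\sigma-2}).$$
Since $p(\omega-\theta_0)=-4\kappa^3+6Mp-12\kappa^2a-8\kappa a^2$, we get $D=O(\kappa^{4\sigma-2}+\kappa^{-1})$.

This proves (4.1) and Theorem 1. ∎

## 5. The focusing case: well-posedness

Let $\nu=-1$. It suffices to verify (3.6) for $\sigma=\frac13$, since a sequence that converges in a smaller Sobolev space also converges in $H^{-1/3}$. In this section $\kappa$ is large and real.

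The kernels of $(2\kappa\pm\partial)^{-1}$ are bounded in $L^\infty\cap H^\sigma$. So (2.2) and duality give
$$\|m-m_1\|_\infty+\|n-n_1\|_\infty\lesssim\kappa^{-\eta}b.\tag{5.1}$$
Let $P_N$ denote Littlewood–Paley projections, with $N\ge1$ dyadic. By (5.1) and the resolvent identity, $b(\kappa)\lesssim b(N)$ for $N\le\kappa\le2N$, and
$$b(\kappa)\lesssim\sum_{N}\frac{\|P_Nq\|_\infty}{\kappa+N}.\tag{5.2}$$

**Lemma 10.** For each $\epsilon>0$ and all $N\ge N(\epsilon)$, with time norms over $[-T,T]$,
$$N^{-1}\|P_Nq\|_{L^2_tL^\infty_x}\le C_\epsilon N^{1/3}\|d(N)\|_{L^2_t}+\epsilon\|b(N)\|_{L^2_t}.$$

*Proof.* We use a short-time Strichartz estimate in the spirit of [BGT]. On a circle of length $\approx1$, let $\mathcal L$ be $-i\partial^2$ or $-N^{-1}\partial^3$, plus any real multiples of $i$ and $\partial$. By van der Corput's second derivative test, the kernel of $e^{t\mathcal L}$ at frequency $N$ is $O(|t|^{-1/2})$ for $|t|\le1/N$.

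Let $I$ be an interval of length $\tau\le1/N$. Apply Duhamel's formula from a time at which $\|f\|_2$ is minimal. The $TT^*$ argument and Young's inequality give
$$\|P_Nf\|_{L^2_IL^\infty}\lesssim\tau^{-1/4}\|f\|_{L^2_IL^2}+\tau^{1/2}\|P_N(\partial_t-\mathcal L)f\|_{L^2_IL^1}.\tag{5.3}$$

Take $\kappa=N$ and $\tau\approx\epsilon^2N^{-4/3}$. For mKdV, first rescale time by the factor $N$, which does not affect the claimed inequality. On each interval of length $\tau$ we shall construct $f$ such that, at each time,
$$\|f\|_2\lesssim d,\qquad\|P_N(\partial_t-\mathcal L)f\|_1\lesssim N^{2/3}b,\qquad N^{-1}\|P_Nq\|_\infty\lesssim\|P_Nf\|_\infty+N^{-\eta}b.\tag{5.4}$$
Squaring (5.3) and summing over the intervals then proves the lemma.

*NLS.* For $\psi=\psi^+$, the Lax pair shows that $Z=\psi_1\psi_2$ satisfies
$$Z_t=i\partial_x(4\kappa Z-Z_x+2q\psi_2^2).$$
Let $E=c_Ie^{-2px}\psi_1^2$ and $f=Em$, where $c_I$ is a constant. These functions are periodic, and
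$$f_t=i\big(4\kappa^2-(\partial+2a)^2\big)f+2i(\partial+2p)(qEm^2).$$
Since $\partial_x\log E=2(qm-a)$, we have $E(t,x)=E(t,0)(1+O(N^{-\eta}))$ and
$$\|\log E\|_{\dot H^\sigma}\lesssim\|qm\|_{H^{\sigma-1}}\lesssim\|m\|_{H^\sigma}\lesssim N^{-1/3}.$$
By (2.11) we can choose $c_I$ so that $|E|\approx1$ on $I$. Together with (5.1), this gives the first and third bounds in (5.4).

If $|\phi|\lesssim1$ and $|\phi'|\lesssim N$, then
$$\|\phi Em^2\|_{H^\sigma}\lesssim\|Em^2\|_{H^\sigma}+N^\sigma\|Em^2\|_2\lesssim N^{-1/3}b.$$
By duality, $\|P_N(qEm^2)\|_1\lesssim N^{-1/3}b$. As $|a|\lesssim N^{-1/3}$, the second bound in (5.4) follows with $\mathcal L=4i\kappa^2-i\partial^2$.

*mKdV.* Put $y=\arctan n+\arctan m$ and $\vartheta=\arctan n-\arctan m$. Then (2.2) becomes
$$y_x=2\kappa\cos y\sin\vartheta,\qquad\vartheta_x=2q+2\kappa\sin y\cos\vartheta .$$
In (2.10) take $\iota=i$. Then $\operatorname{Im}\Xi=-y/2$ and $\Xi_x=\kappa e^{-i\vartheta}\cos y$.

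Use $X=\operatorname{Re}\Xi/\kappa$ as the space variable. Its period $p/\kappa$ is independent of time, and $X_x=\cos y\cos\vartheta=1+O(b^2)$. At fixed $X$, (2.10) gives $y_t=-4\kappa\cos^2y\;q_X$. Hence $f=\tan y$ satisfies $f_t=-4\kappa q_X$. Moreover
$$f_X=\frac{2\kappa\tan\vartheta}{\cos^2y},\qquad2q=\partial_X(\cos y\sin\vartheta)+2\kappa\sin y\,(\sin\vartheta\tan\vartheta-\cos\vartheta).$$
Consequently, in the original time variable,
$$f_t+f_{XXX}-4\kappa^2f_X=\kappa\,\partial_X^2\mathcal R_1+\kappa^2\partial_X\mathcal R_2,\qquad|\mathcal R_1|+|\mathcal R_2|\lesssim(|m|+|n|)^3.$$
After applying $P_N$ in the variable $X$, the right side has $L^1$ norm $\lesssim N^3d^2b\lesssim N^{5/3}b$. Rescaling time gives the second bound in (5.4). The first bound is clear.

For the third, (5.1) gives $f=-4\kappa(4\kappa^2-\partial_x^2)^{-1}q+O(N^{-\eta}b)$. View $P_N$ as convolution on $\mathbb R$ with a rescaled Schwartz function. Its versions in the variables $x$ and $X$ then differ on $L^\infty$ by $O(\|X_x-1\|_\infty)=O(b^2)$. Bernstein's inequality finishes the proof. ∎

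**Proof of Theorem 2(a).** Put
$$x_N=N^{-2/3}\|P_Nq\|_{L^2_tL^\infty_x},\qquad y_N=N^{1/3}\|b(N)\|_{L^2_t},\qquad z_N=N^{2/3}\|d(N)\|_{L^2_t},$$
with $y_N=z_N=0$ for the finitely many small $N$ excluded above. Let $\|x\|_K^2=\sum_N\min(1,N/K)^{1/2}x_N^2$, which is finite for smooth solutions.

By (5.2), $y_N\lesssim\sum_{N'}\min(N/N',N'/N)^{1/3}x_{N'}$. So Schur's test gives $\|y\|_K\lesssim\|x\|_K$ uniformly in $K$. Lemma 10, together with Bernstein's inequality for $N<N(\epsilon)$, gives
$$\|x\|_K\le C_\epsilon(\|z\|_K+K^{-1/4})+\epsilon\|y\|_K .$$
Choosing $\epsilon$ small, we get $\|y\|_K\lesssim\|z\|_K+K^{-1/4}$.

The bounds on $m-m_1$ and $n-n_1$ show that
$$\sum_{N\ge K}z_N^2\lesssim\sup_t\sum_\xi(K+|\xi|)^{-2/3}|\hat q(t,\xi)|^2+K^{-4\eta}.$$
By (2.8), $\|z\|_K\to0$ as $K\to\infty$, uniformly along a convergent sequence of data. Finally, Proposition 5(a),(b) gives, for dyadic $K\le\kappa$,
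$$|D(t,\kappa)|\lesssim K^{-1}+\int_K^\infty\!\!\int_{-T}^T\varkappa^{-1/3}b(\varkappa)^2\,dt\,d\varkappa\lesssim K^{-1}+\|y\|_K^2 .$$
This proves (3.6). ∎

## 6. The focusing case: ill-posedness

We prove Theorem 2(b). Write $u_0=u(0)$. Let $N\in2\pi\mathbb N$ be large, let $\lambda=N^{2/3}$, and let $\chi\in C_c^\infty(0,1)$ be real and nonzero. On $[0,1]$ take the data
$$q_N(0)=u_0+\lambda\chi(\lambda x)e^{iNx}\quad\text{(NLS)},\qquad q_N(0)=u_0+\lambda\chi(\lambda x)\cos Nx\quad\text{(mKdV)}.$$
They are bounded in $H^{-1/3}$, converge to $u_0$ in $H^s$ for every $s<-\frac13$, and have $M\lesssim\lambda$. We write $q=q_N$ and use §2 and (5.2) with $\sigma=\frac13$.

**Step 1: the wave packet stays concentrated.** Let $\mathcal A=\partial-iN$ for NLS and $\mathcal A=N^{-1}(\partial^2+N^2)$ for mKdV. Put $A=\|\mathcal Aq(t)\|_2$. Cauchy–Schwarz gives $\|\hat q\|_{\ell^1}^2\lesssim M+M^{1/2}A\lesssim\lambda^2(1+A/N)$. Therefore
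$$\int|q|^4\lesssim N^2+NA,\qquad\int|q|^6\lesssim N^{4/3}(N^2+A^2).\tag{6.1}$$

For NLS, the quantity $\mathcal H=A^2-\int|q|^4$ is conserved. For mKdV, the quantities $E_1=\int(q_x^2-q^4)$ and $E_2=\int(q_{xx}^2-10q^2q_x^2+2q^6)$ are conserved. We combine them as in the stability theory of breathers [AM]:
$$\mathcal H=N^{-2}E_2-2E_1+N^2M=A^2-\frac43\int q^4+\frac{10}{3N}\int q^3\mathcal Aq+\frac2{N^2}\int q^6 .$$
By (6.1), the last two terms are $o(N^2+A^2)$.

At time zero,
$$A\le N\big(\|u_0\|_2+2\|\chi'\|_2+o(1)\big),\qquad\int|q|^4\ge N^2\big(\tfrac38\|\chi\|_4^4-o(1)\big).$$
Multiply $\chi$ by a large fixed constant, so that $\mathcal H\le-N^2$ for large $N$. Conservation of $\mathcal H$ and (6.1) then give, uniformly in time,
$$A\lesssim N,\qquad\|\hat q\|_{\ell^1}\lesssim\lambda,\qquad I_N(t):=N^{-2}\int|q|^4\approx1.\tag{6.2}$$

**Step 2: evaluation of $D$.** By (6.2), the part of $q$ at frequencies $|\xi|\le N/2$ is bounded in $L^2$. So (5.2) gives $b\lesssim\kappa^{-1/2}+\lambda/(\kappa+N)$, and Proposition 5(b) gives
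$$|\mathcal E|\lesssim\kappa^{-4/3}+\kappa^{-1/3}N^{4/3}(\kappa+N)^{-2}.\tag{6.3}$$

Now let $\kappa=kN$, with $k$ in a compact subset of $(0,\infty)$. Then $b\lesssim N^{-1/3}$ and $d\lesssim N^{-2/3}$. For NLS put $q_+=q$ and $q_-=0$. For mKdV let $q_\pm$ be the positive and negative frequency parts of $q$, with the zero mode shared equally. In both cases $\|(\partial\mp iN)q_\pm\|_2\lesssim N$.

Replacing $\partial$ by $\pm iN$ in $N(2\kappa+\partial)^{-1}q_\pm$ or $N(2\kappa-\partial)^{-1}q_\pm$ therefore causes an error that is $O(1)$ in $L^2$ and $O(\lambda)$ in $L^\infty$. This error is $O(N^{1/3})$ in $L^4$, whereas $\|q\|_4\approx N^{1/2}$. The nonlinear terms in (2.2) contribute $O(b^2\|q\|_4)$ to $Nm$ and $Nn$ in $L^4$. Put $\zeta=(2k+i)^{-1}$. Up to $o(N^{1/2})$ in $L^4$, we thus have
$$Nm=\bar\zeta r,\quad Nn=-\bar\zeta q\quad\text{(NLS)};\qquad Nm=-\zeta q_+-\bar\zeta q_-,\quad Nn=-\bar\zeta q_+-\zeta q_-\quad\text{(mKdV)}.$$
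For mKdV, the identity $\int\partial_x(q_+^jq_-^{4-j})=0$ shows that $\int q_+^jq_-^{4-j}=O(\lambda^2M^{1/2})=o(N^2)$ when $j\ne2$.

Substituting in Proposition 5(b), we obtain
$$N\mathcal E(kN)=e_*(k)I_N(t)+o(1),\qquad e_*(k)=\begin{cases}-4(2k-i)^{-3}&\text{NLS},\\-64k(4k^2+1)^{-3}&\text{mKdV}.\end{cases}$$
The integral $c_*=\int_0^\infty e_*\,dk$ equals $1$ for NLS and $-4$ for mKdV. The ranges where $k$ is small or large are controlled by (6.3). So Proposition 5(a),(b) gives, for each fixed large $K$,
$$D_N(t,K)=-c_*\int_0^tI_N\,dt'+O(K^{-1/3})+o(1)\qquad(N\to\infty).\tag{6.4}$$

**Step 3: conclusion.** Fix $t$, and apply §3 with any $\sigma\in(\frac13,\frac12)$. By (6.4), Lemma 4 and Proposition 5(c), a subsequence of $(u_N(t),D_N(t,\cdot))$ converges to a limit pair. The smooth solution $u$ provides another limit pair, $(u(t),D(t,\cdot))$. By Proposition 6, along the subsequence,
$$u_N(t)\to G_\theta u(t),\qquad D_N(t,\cdot)\to D(t,\cdot)+\theta$$
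for some real $\theta$. Let $K\to\infty$ in (6.4), and use Proposition 5(a) and (6.2). This gives $c|t|\le|\theta|\le C|t|$, with $c,C>0$ independent of $t$.

Choose $\xi$ with $\hat u_0(\xi)\ne0$, taking $\xi\ne0$ for mKdV. For small $t\ne0$ we have $\hat u(t,\xi)\ne0$, and $G_\theta$ multiplies this coefficient by $e^{2i\theta}\ne1$ or by $e^{i\xi\theta}\ne1$. Hence $u_N(t)\not\to u(t)$ in $\mathcal D'$. ∎
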